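\documentclass[twoside,12pt]{article}

\usepackage{amssymb,amsmath}

\newenvironment{proof}{\begin{trivlist}\item[]{\it
Proof.}}{\hfill$\square$\end{trivlist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\mz{{\mathbb{Z}}}
\def\coo{{\cal{O}}}
\def\ogq{{\cal{O}}(G_q)}
\def\obq{{\cal{O}}(B_q)}
\def\opq{{\cal{O}}(P_q)}
\def\ccc{{\cal{C}}}
\def\cyy{{\cal{Y}}}
\def\cbb{{\cal{B}}}
\def\qt{{\cal{T}}_q}
\def\sk{{\mathrm{Sk}}(G_q)}
\def\Hom{{\mathrm{Hom}}}
\def\RHom{{\mathrm{RHom}}}
\def\End{{\mathrm{End}}}
\def\Ext{{\mathrm{Ext}}}
\def\HH{{\mathrm{HH}}}
\def\Tr{{\mathrm{Tr}}}
\def\ch{{\mathrm{ch}}}
\def\bx{\boxtimes}

\begin{document}

\title{Coinvariants of commuting pairs in quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
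The conjugation invariants of a commuting pair in a quantum group $G_q$,
that is, the skein algebra of the torus, are determined for every reductive
group $G$ with simply connected derived subgroup. The base field and the
parameter $q$ are arbitrary, so roots of unity are included. The answer is
the algebra of Weyl group invariants in a quantum torus. The case $q=1$ is a
Chevalley restriction theorem for commuting pairs in all characteristics.
The result is deduced from a description of the category of covariants of
$\ogq$, which is built from representation rings of Levi subgroups, one for
each dominant weight. The higher Hochschild homology of this category is
computed as well.
\end{abstract}

\bigskip

\section{Introduction}\label{sec:intro}

Restriction to a maximal torus $T$ identifies the class functions on a
reductive group $G$ with the representation ring $k[T]^W$. Domokos and
Lenagan \cite{dl} established the quantum form of this fact for the classical
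groups and generic $q$. The cocommutative elements of $\ogq$ form a copy of
the representation ring, so do the adjoint coinvariants, and this gives
generators and relations for both. These results concern a single element
of the group. The next case is that of two commuting elements. Here one
expects $k[T\times T]^W$, or a deformation of it. However, the commutation
relations might produce invariants that vanish on $T\times T$, and excluding
them is a much harder problem.

In the classical setting and in characteristic zero, Joseph \cite{j97} proved
that invariants of pairs extend from a Cartan subalgebra to the Lie algebra.
Injectivity of restriction from the commuting scheme was known for some
classical groups, see for example \cite{vac}. It was obtained in general by
Li, Nadler and Yun \cite{lny}, using Langlands duality. The analogue for
differential operators is the theorem of Levasseur and Stafford \cite{ls} on
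the kernel of the Harish-Chandra homomorphism.

For a quantum group, the invariants of a commuting pair form the skein
algebra of the two-dimensional torus. When $q$ is generic, this algebra is
also the Hamiltonian reduction of the algebra of quantum differential
operators on $G$ by conjugation, see \cite{bbj}, \cite{cooke}. Frohman and
Gelca \cite{fg} identified it with the invariants of a quantum torus when
$G=SL(2)$. Gunningham, Jordan and Vazirani \cite{gjv1}, \cite{gjv2} did so
for $GL(N)$ and $SL(N)$ with $q$ generic, and Wen \cite{wen} treated a
two-parameter version for $GL(N)$. These proofs depend on diagrams or on
Schur--Weyl duality. We do not know of an earlier treatment of all types,
even for generic $q$.

We turn to the contents of this paper. The main result,
Theorem~\ref{thm:main}, says that restriction to the maximal torus is an
algebra isomorphism
\[\sk\cong\qt^W\]
from the skein algebra onto the invariants of a quantum torus. It holds for
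every reductive $G$ with simply connected derived subgroup, every field, and
every $q\neq0$. For $q=1$ it extends the theorem of \cite{lny}, for these
groups, to arbitrary characteristic (Corollary~\ref{cor:classical}). Some
assumption on $G$ is necessary, since a Klein four-subgroup of $PGL(2)$ lies
in no torus.

The proof treats the second member of the pair through the covariants of the
first. Covariants can be composed, so they form a category, in which the ring
studied in \cite{dl} is the endomorphism ring of the trivial module. We show
in Theorem~\ref{thm:leading} that the endomorphism ring of the tilting module
of highest weight $\nu$, taken modulo smaller tilting modules, is the
representation ring of the Levi subgroup attached to $\nu$. The main theorem
follows by taking traces. The same argument gives the higher Hochschild
homology (Theorem~\ref{thm:higher}).

Several ideas are borrowed. Filtering by the highest weight of a covariant is
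modelled on the theory of lowest $K$-types, and on the decompositions of
categories of equivariant sheaves in \cite{bez} and \cite{svdb}. The use of
the Parthasarathy--Ranga Rao--Varadarajan components for surjectivity goes
back to \cite{j97}. Section~\ref{sec:borel} adapts van der Kallen's excellent
filtrations \cite{vdk}, which are combined with Steinberg's basis also in
\cite{svdk}. Statements like Proposition~\ref{prop:borel} are familiar from
the localization theory of quantum groups \cite{bk}, \cite{tan}. It is proved
here because we need it for all $q$, and no novelty is claimed for it.


\section{Covariants of $\ogq$}\label{sec:covariants}

Let $k$ be a field, and let $G$ be a split connected reductive group with
simply connected derived subgroup. Write $\Lambda$ for the character lattice
of a maximal torus $T$, $\Lambda^+$ for the dominant weights, $\alpha_i$ for
the simple roots, and $W$ for the Weyl group, with simple reflections $s_i$
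and longest element $w_0$. Choose $\omega_i\in\Lambda$ with
$\langle\omega_i,\alpha_j^{\vee}\rangle=\delta_{ij}$. The stabilizer of a
weight $\mu$ is $W_{\mu}$, and the dominant weight in its orbit is $\mu^+$.
Weights are compared in the dominance order. A finite set
$\pi\subset\Lambda^+$ is {\it saturated} if it contains every dominant weight
lying below one of its elements.

Fix a rational $W$-invariant inner product with $(\alpha_i,\alpha_i)\in2\mz$.
Fix any $q\in k^{\times}$, together with a root of $q$ in $k$ which makes all
the powers $q^{(\mu,\nu)}$ meaningful. A {\it $G_q$-module} is a
$\Lambda$-graded integrable module over Lusztig's divided power form of the
quantized enveloping algebra, specialized at $q$. We use the comultiplication
\[\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad
\Delta(F_i)=F_i\otimes 1+K_i^{-1}\otimes F_i,\]
which is opposite to the one in \cite{lus}. These modules are the right
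comodules over the Hopf algebra $\ogq$.

Let $B$ be the Borel subgroup corresponding to the $E_i$. For a parabolic
subgroup $P\supseteq B$ we have the quotient Hopf algebra $\opq$, whose
comodules are the $P_q$-modules. The one-dimensional $B_q$-module of weight
$\mu$ is $k_{\mu}$, and its matrix coefficient is $e^{\mu}$. The $e^{\mu}$
span a copy of $k[T]=k[\Lambda]$ in $\obq$. We abbreviate $\Hom_{G_q}$ and
$\Hom_{B_q}$ to $\Hom_G$ and $\Hom_B$. The dual $Z^*$ is taken on the side
for which $\Hom(X,Z^*\otimes Y)=\Hom(Z\otimes X,Y)$.

The braiding is $c_{X,Y}=\tau\circ R$, where $\tau$ is the flip. On
$X_{\mu}\otimes Y_{\nu}$ the operator $R$ is $q^{(\mu,\nu)}$, plus terms
which apply $E$'s to the first factor and $F$'s to the second. In particular,
$c_{X,Y}$ is defined when $X$ is only a $B_q$-module.

Write $V_{\lambda}$ for the Weyl module of highest weight $\lambda$,
$\nabla_{\lambda}$ for its contravariant dual, and $T_{\lambda}$ for the
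indecomposable tilting module. Tilting modules are finite dimensional
throughout. The following facts hold for all $k$ and $q$; see \cite{apw},
\cite{don}, \cite{kan}, \cite{lus}, \cite{rh}, \cite{wood}.

\begin{itemize}
\item[(S1)] $\Ext^i_G(V_{\lambda},\nabla_{\mu})$ is $k$ if $i=0$ and
$\lambda=\mu$, and is zero otherwise. Tensor products and restriction to Levi
subgroups preserve the existence of a filtration by Weyl modules, or by dual
Weyl modules. A module filtered by Weyl modules with highest weights in a
saturated set $\pi$ embeds, with Weyl filtered cokernel, in a tilting module
with highest weights in $\pi$.

\item[(S2)] Let $\coo(\pi)\subset\ogq$ be the coefficient space of the
modules with all weights in $W\pi$. If $\lambda$ is maximal in the saturated
set $\pi$, then
$\coo(\pi)/\coo(\pi\setminus\lambda)\cong V_{\lambda}^*\otimes\nabla_{\lambda}$
as bicomodules.

\item[(S3)] $\Ext_B=\Ext_G$ on $G_q$-modules. If $P$ is the minimal parabolic
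subgroup attached to a simple root $\alpha$, and
$\langle\gamma,\alpha^{\vee}\rangle=1$, then derived induction from $B_q$ to
$P_q$ kills $Z\otimes k_{\gamma}\otimes Z'$ for all $P_q$-modules $Z,Z'$.
\end{itemize}

The {\it category of covariants} $\ccc$ has the tilting modules as objects.
The space $\Hom_{\ccc}(X,Y)$ is generated by symbols $[f]$, linear in $f$,
where $f\in\Hom_G(Z\otimes X,Y\otimes Z)$ and $Z$ is tilting. The relations
are
\[[(1\otimes u)f]=[f(u\otimes1)]
\quad\mbox{ for } f:Z'\otimes X\to Y\otimes Z,\quad u:Z\to Z'.\]
Composition is given by $[g][f]=[(g\otimes1)(1\otimes f)]$.

To explain the name, let $N$ be a $B_q$-module, and let $N\bx\opq$ be the
space $N\otimes\opq$ with the twisted adjoint coaction
\begin{equation}\label{eq:coaction}
n\otimes h\mapsto\sum n_0\otimes h_2\otimes S^{-1}(h_1)n_1h_3,
\end{equation}
the last factor being read in $\obq$. If $N$ is a $G_q$-module and $P=G$, the
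same formula defines a $G_q$-module. A subquotient $Z^*\otimes Z'$ of the
bicomodule $\opq$ gives the subquotient $Z^*\otimes N\otimes Z'$ of
$N\bx\opq$. The coinvariants in $k\bx\ogq$ are the cocommutative elements.

Given $f:Z\otimes X\to Y\otimes Z$, choose a weight basis $z_i$ of $Z$ with
coaction $z_j\mapsto\sum z_i\otimes u_{ij}$. Write
$f(z_i\otimes x)=\sum_jf_{ji}(x)\otimes z_j$, and set
\[\hat f(x)=\sum_{i,j}f_{ji}(x)\otimes u_{ij}.\]
This is the adjoint map $X\to Z^*\otimes Y\otimes Z$, followed by the
coefficient map.

\begin{lemma}\label{lem:covariants}
The assignment $[f]\mapsto\hat f$ is an isomorphism from $\Hom_{\ccc}(X,Y)$
onto $\Hom_G(X,Y\bx\ogq)$. It turns composition in $\ccc$ into composition of
the $\ogq$-linear extensions $X\bx\ogq\to Y\bx\ogq$.
\end{lemma}

\begin{proof}
The defining relations and the composition rule are respected, directly from
the formula for $\hat f$. We show by induction on the saturated set $\pi$ that
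the span of the symbols with $Z=T_{\lambda}$, $\lambda\in\pi$, maps
bijectively onto $\Hom_G(X,Y\bx\coo(\pi))$. Let $\lambda$ be maximal in
$\pi$. By (S1) and (S2), the quotient of this space by its predecessor is
$\Hom_G(V_{\lambda}\otimes X,Y\otimes\nabla_{\lambda})$, and the natural map
to it from $\Hom_G(T_{\lambda}\otimes X,Y\otimes T_{\lambda})$ is onto.

Suppose $f$ lies in the kernel of this last map. By (S1) we can write
$f=f_1+f_2$, where $f_1$ kills $V_{\lambda}\otimes X$, and $f_2$ has image in
$Y\otimes\ker(T_{\lambda}\to\nabla_{\lambda})$. Applying (S1) and its dual
again, we get $f_1=f'(u\otimes1)$ and $f_2=(1\otimes u')f''$, where $u$ maps
$T_{\lambda}$ to, and $u'$ maps to $T_{\lambda}$ from, tilting modules with
highest weights in $\pi\setminus\lambda$. So $[f]$ lies in the span belonging
to $\pi\setminus\lambda$, which completes the induction.
\end{proof}

The {\it algebra of coinvariants of a commuting pair} is the trace of $\ccc$:
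\[\sk=\HH_0(\ccc)=\Big(\bigoplus_X\End_{\ccc}(X)\Big)\Big/
{\mathrm{Span}}\{[g][f]-[f][g]\}.\]
It is spanned by the classes of maps $f:Z\otimes X\to X\otimes Z$. The
product of $f$ with $f':Z'\otimes X'\to X'\otimes Z'$ is the class of
\begin{equation}\label{eq:product}
f\cdot f'=(1\otimes c_{X',Z}^{-1}\otimes1)(f\otimes f')
(1\otimes c_{Z',X}\otimes1).
\end{equation}

In topological language, $\ccc$ is the skein category of the annulus and
$\sk$ is the skein algebra of the torus, both taken for the ribbon category
of tilting modules. The class of $f$ is a coupon whose strands $Z$ and $X$
are closed up along the two cycles, and \eqref{eq:product} is stacking. When
$q$ is not a root of unity and $k$ has characteristic zero, all finite
dimensional modules are tilting, and this is the algebra studied in
\cite{cooke} and \cite{gjv2}. Only the algebraic definition is used below.


\section{Restriction to the maximal torus}\label{sec:restriction}

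Let $\qt$ be the quantum torus with basis $t^{\mu,\nu}$
$(\mu,\nu\in\Lambda)$ and multiplication
\[t^{\mu,\nu}\,t^{\mu',\nu'}=q^{(\mu',\nu)-(\mu,\nu')}\,t^{\mu+\mu',\nu+\nu'}.\]
The Weyl group acts by the automorphisms $t^{\mu,\nu}\mapsto t^{w\mu,w\nu}$.

Restricting the coefficients of $\hat f$ to $T$ gives a weight preserving map
$r(f)\in\Hom(X,Y)\otimes k[\Lambda]$, and $r$ respects composition. For
$f\in\End_{\ccc}(X)$ let $\ch_{\nu}(f)\in k[\Lambda]$ be the trace of $r(f)$
on $X_{\nu}$. These traces vanish on commutators, so they combine to a linear
map $\ch:\sk\to\qt$. Explicitly,
\[\ch(f)=\sum_{\mu,\nu}\Tr(\tau f\mid Z_{\mu}\otimes X_{\nu})\,t^{\mu,\nu},\]
where $\Tr$ is the trace of the indicated diagonal block.

\begin{proposition}\label{prop:ch}
We have $\ch(f\cdot f')=\ch(f)\,\ch(f')$, and the image of $\ch$ lies in
$\qt^W$.
\end{proposition}

\begin{proof}
In both braidings in \eqref{eq:product}, the off-diagonal terms raise the
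weight of the primed factor. The map $f\otimes f'$ preserves the total weight
of the primed factors, so these terms contribute nothing to a diagonal
entry. The diagonal terms contribute $q^{(\mu',\nu)}q^{-(\nu',\mu)}$, which
proves the first statement.

Fix $i$, and decompose $Z$ and $X$ according to the cosets of $\mz\alpha_i$
in $\Lambda$. The summands are tilting modules for the quantum $SL(2)$
attached to $\alpha_i$, and the diagonal blocks of $f$ are homomorphisms.
Within a coset a weight is determined by its value on $\alpha_i^{\vee}$, and
$s_i$ changes the sign of this value. So invariance under $s_i$ follows from
the case of $SL(2)$, which is Lemma~\ref{lem:sl2} in Appendix B.
\end{proof}

For $\nu\in\Lambda^+$ put $\nu^-=w_0\nu$. The lowest weight space of
$T_{\nu}$ is a line, hence
\[h_{\nu}=\ch_{\nu^-}:\End_{\ccc}(T_{\nu})\to k[\Lambda]\]
is an algebra homomorphism. It kills every composition through a module
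$T_{\kappa}$ with $\kappa\not\geq\nu$, since $\nu^-$ is not a weight of such
a module.

\begin{proposition}\label{prop:onto}
The image of $h_{\nu}$ is $k[\Lambda]^{W_{\nu^-}}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:ch} the image consists of invariants, and it is
enough to show that $\ch_{\nu}$ maps $\End_{\ccc}(T_{\nu})$ onto
$k[\Lambda]^{W_{\nu}}$. For
$f:T_{\lambda}\otimes T_{\nu}\to T_{\nu}\otimes T_{\lambda}$, the element
$\ch_{\nu}(f)$ involves only those $e^{\mu}$ with $\mu^+\leq\lambda$. For
$\mu\in W\lambda$ let $a_{\mu}(f)$ be the coefficient of $e^{\mu}$. By
induction on $\lambda$, it suffices to prove that the functionals $a_{\mu}$
are linearly independent as $\mu$ runs over representatives of the
$W_{\nu}$-orbits in $W\lambda$.

The number $a_{\mu}(f)$ is the diagonal entry of $\tau f$ at
$v_{\mu}\otimes v_{\nu}$, where $v_{\mu}\in V_{\lambda}$ is the extremal
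vector of weight $\mu$ and $v_{\nu}\in V_{\nu}$ is the highest weight vector.
It depends only on the induced map
$V_{\lambda}\otimes V_{\nu}\to\nabla_{\nu}\otimes\nabla_{\lambda}$, and by
(S1) every homomorphism between these modules is so induced. Put
$M=V_{\nu}\otimes V_{\lambda}$ and $x_{\mu}=v_{\nu}\otimes v_{\mu}$. The
braiding sends $x_{\mu}$ to a non-zero multiple of $v_{\mu}\otimes v_{\nu}$,
and $\nabla_{\nu}\otimes\nabla_{\lambda}$ is the contravariant dual of $M$.
So these homomorphisms correspond to the contravariant bilinear forms on $M$,
and up to a non-zero factor $a_{\mu}$ is evaluation at $(x_{\mu},x_{\mu})$.

Refine the dominance order to a total order. By (A1) in Appendix A, $M$ has
submodules $M_{>\kappa}\subset M_{\geq\kappa}$ such that
$M_{\geq\kappa}/M_{>\kappa}$ is a direct sum of copies of $V_{\kappa}$, and
$M/M_{\geq\kappa}$ has a Weyl filtration. By Lemma~\ref{lem:fold}, for
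$\kappa=(\nu+\mu)^+$ the vector $x_{\mu}$ lies in $M_{\geq\kappa}$ and maps
to an extremal vector in one of these copies. Different $W_{\nu}$-orbits give
different copies.

Take the standard contravariant form on the copy belonging to $\mu$, and zero
on the other copies. By (S1) this extends to a contravariant form on
$M/M_{>\kappa}$. For the resulting form on $M$ we have $a_{\mu}\neq0$, while
$a_{\mu'}=0$ whenever $(\nu+\mu')^+\geq\kappa$ and $\mu'\notin W_{\nu}\mu$.
This triangularity proves the independence.
\end{proof}


\section{Covariants of the Borel subgroup}\label{sec:borel}

In this section the covariants of $\obq$ are compared with those of $\ogq$.
For $\mu\in\Lambda$, the {\it Demazure module} $D_{\mu}$ is the
$B_q$-submodule of $V_{\mu^+}$ generated by an extremal vector of weight
$\mu$. Write $\gamma\prec\mu$ if either $\gamma^+<\mu^+$, or $\gamma^+=\mu^+$
and $\gamma>\mu$. Then $D_{\mu}$ has simple top $k_{\mu}$, and its other
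weights are $\prec\mu$. For a saturated set $\pi$, let
$\coo_B(\pi)\subset\obq$ be the coefficient space of the $B_q$-modules with
all weights in $W\pi$. This is a finite dimensional coalgebra.

\begin{lemma}\label{lem:qh}
The dual algebra of $\coo_B(\pi)$ is quasi-hereditary for the order $\prec$,
with standard modules $D_{\mu}$, $\mu\in W\pi$.
\end{lemma}

\begin{proof}
Let $U^+$ be the algebra generated by the divided powers of the $E_i$. The
projective cover of $k_{\mu}$ is the largest quotient, with weights in
$W\pi$, of the free $U^+$-module on a generator of weight $\mu$. Take
$\kappa$ far inside the dominant chamber, so that $\lambda=\mu-w_0\kappa$ is
dominant. The module
$N=v_{\lambda}\otimes V_{\kappa}\subset V_{\lambda}\otimes V_{\kappa}$ is
generated by a vector $x$ of weight $\mu$. It agrees with the free module up
to a height which is as large as we please. So the projective cover is also
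the largest quotient of $N$ with weights in $W\pi$.

By Lemma~\ref{lem:flag}, intersecting $N$ with the filtration (A1) gives a
filtration by Demazure modules. By Lemma~\ref{lem:fold}, $x$ belongs to the
step with highest weights $\geq\mu^+$, and maps to an extremal vector in a
copy of $V_{\mu^+}$. Hence the top factor is $D_{\mu}$, and every other
factor $D_{\gamma}$ has $\gamma^+>\mu^+$. The factors with
$\gamma^+\notin\pi$ form a submodule. This submodule dies in every quotient
with weights in $W\pi$, because $D_{\gamma}$ is generated in weight $\gamma$.
The projective cover is therefore filtered by the remaining factors, as
required.
\end{proof}

By the general theory of quasi-hereditary algebras (see \cite{cps} and the
appendix of \cite{don}) there are costandard modules $Q_{\mu}$, independent
of $\pi$, with two properties. First, $\Ext^i_B(D_{\gamma},Q_{\mu})$ is $k$
if $i=0$ and $\gamma=\mu$, and is zero otherwise. Second, the bicomodule
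$\coo_B(\pi)$ has a filtration with factors $D_{\mu}^*\otimes Q_{\mu}$,
$\mu\in W\pi$.

For $w\in W$ put
\[\eta_w=\sum_{i\,:\,ws_i>w}\omega_i,\qquad\sigma_w=w\eta_w.\]
By Steinberg's theorem \cite{st}, the $e^{\sigma_w}$ form a basis of
$k[\Lambda]$ over $k[\Lambda]^W$. (This is the image of his basis under
$w_0$.) For a $G_q$-module $Y$ define
\[\theta_w:Y\bx\ogq\to Y\bx\obq,\qquad
y\otimes h\mapsto q^{(\sigma_w,\gamma)}\,y\otimes e^{\sigma_w}\bar h
\quad(y\in Y_{\gamma}),\]
where $\bar h$ is the image of $h$. The map $\theta_w$ is $\ogq$-linear. It
is a $B_q$-homomorphism, since the scalar is the one occurring in
$c_{k_{\sigma_w},Y}$.

\begin{proposition}\label{prop:borel}
Let $X$ and $Y$ be tilting. Then $\Ext^i_B(X,Y\bx\obq)=0$ for $i>0$, and the
maps $\theta_w$ induce an isomorphism
\[\bigoplus_{w\in W}\Hom_G(X,Y\bx\ogq)\longrightarrow\Hom_B(X,Y\bx\obq).\]
\end{proposition}

\begin{proof}
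The braidings $Z^*\otimes Y\to Y\otimes Z^*$ give isomorphisms
$Y\bx\opq\cong Y\otimes(k\bx\opq)$ for $P=G$ and $P=B$, under which
$\theta_w$ acts on the second factor only. So we may move $Y$ across to $X$
and assume $Y=k$, at the price of knowing only that $X$ has a Weyl
filtration. By the long exact sequence we may take $X=V_{\kappa}$. We omit
the prefix $k\bx$ from now on. Let $\cbb_0$ be the set of elements of weight
zero in the crystal of $X$, and for $\lambda\in\Lambda$ put
\[n_{\lambda}=\#\{b\in\cbb_0\mid
\varepsilon_i(b)\leq\langle\lambda,\alpha_i^{\vee}\rangle\mbox{ for all }i\}.\]
This number is zero unless $\lambda$ is dominant.

We begin with the right hand side. We have
\[\Ext^i_B(X,D_{\mu}^*\otimes Q_{\mu})=\Ext^i_B(D_{\mu}\otimes X,Q_{\mu}).\]
By Lemma~\ref{lem:flag} this vanishes for $i>0$. For $i=0$ its dimension is
$n_{\lambda-\eta_w}$, where $\mu=w\lambda$, $\lambda$ is dominant, and $w$ is
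longest in $wW_{\lambda}$. If $w$ is not longest in its coset, then
$\lambda-\eta_w$ is not dominant. So the higher $\Ext$ groups vanish, and
\begin{equation}\label{eq:count}
\dim\Hom_B(X,\coo_B(\pi))=\sum_{\lambda\in\pi}\sum_{w\in W}n_{\lambda-\eta_w}.
\end{equation}

Next we prove injectivity. By (S2), $\Hom_G(X,\ogq)$ is filtered with factors
$\Hom_G(V_{\lambda}\otimes X,\nabla_{\lambda})$. Restrict a covariant of
filtration degree $\lambda$ to $T$ and take the coefficient of $e^{\lambda}$.
This identifies the factor with the space of functionals on $X_0$ that kill
the images of the $F_i^{(n)}$, $n>\langle\lambda,\alpha_i^{\vee}\rangle$. By
(A4) that space is spanned by the dual canonical basis elements $b^*$ counted
by $n_{\lambda}$.

For each $b\in\cbb_0$ choose a covariant $m_b$ of degree
$\lambda_b=\sum\varepsilon_i(b)\omega_i$ with leading coefficient $b^*$.
Multiplying by the character of $V_{\gamma}$, which is a cocommutative
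element, adds $\gamma$ to the degree and keeps the leading coefficient.
Therefore the $m_b$ form a basis of $\Hom_G(X,\ogq)$ over the ring
$k[\Lambda]^W$ spanned by these characters. The restriction of $m_b$ to $T$
is $b^*e^{\lambda_b}$ plus lower terms, so these restrictions are linearly
independent over $k[\Lambda]$. Together with Steinberg's theorem, this shows
that our map is injective.

Finally, the set $\pi_w=\{\lambda\in\Lambda^+\mid\lambda+\eta_w\in\pi\}$ is
saturated, and $\theta_w$ maps $\coo(\pi_w)$ into $\coo_B(\pi)$. The space
$\bigoplus_w\Hom_G(X,\coo(\pi_w))$ has the dimension \eqref{eq:count}. It
therefore maps onto $\Hom_B(X,\coo_B(\pi))$, and we let $\pi$ grow.
\end{proof}


\section{The leading part of a covariant}\label{sec:leading}

Throughout this section $\pi$ is a saturated set and $\nu$ is a maximal
element of $\pi$. Put
\[T_{\pi}=\bigoplus_{\kappa\in\pi}T_{\kappa},\qquad A=\End_{\ccc}(T_{\pi}).\]
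Let $e_{\kappa}\in A$ be the projection onto $T_{\kappa}$, and let
$e=1-e_{\nu}$. Then $A/AeA$ is the quotient of $\End_{\ccc}(T_{\nu})$ by the
span of the compositions through the other $T_{\kappa}$, and $h_{\nu}$ is
defined on it.

For a complex $L$ of right $A$-modules put
\[\Phi(L)={\mathrm{cone}}\big(Le\otimes^{\mathrm{L}}_{eAe}eA\to L\big),\]
using the bar resolution. This is an exact functor on the derived category.
It kills $eA$, and it preserves the property of having cohomology bounded
above. If $Le$ is acyclic then $\Phi(L)\cong L$. Also $H^0\Phi(A)=A/AeA$.

Let $\cyy$ be the category of right $\ogq$-modules which are also right
$\obq$-comodules, the coaction on $mh$ being
$\sum m_0h_2\otimes S^{-1}(\bar h_1)m_1\bar h_3$. It is a Grothendieck
category containing all the modules $N\bx\opq$. The forgetful functor to
$B_q$-modules has the exact left adjoint $N\mapsto N\bx\ogq$. Hence, for
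$M\in\cyy$, the complex
\[\RHom_{\cyy}(T_{\pi}\bx\ogq,M)\]
computes $\Ext_B(T_{\pi},M)$. By Lemma~\ref{lem:covariants} it is a complex
of right $A$-modules. For a $B_q$-module $N$ define
\[\Psi_P(N)=\Phi\big(\RHom_{\cyy}(T_{\pi}\bx\ogq,\,N\bx\opq)\big).\]
A short exact sequence in $N$ gives an exact triangle.

\begin{lemma}\label{lem:psi}
\begin{itemize}
\item[(i)] $\Psi_B(T_{\kappa})=0$ for $\kappa\in\pi\setminus\nu$, and
$\Psi_B(T_{\nu})\cong\Phi(A)^{\oplus|W|}$.
\item[(ii)] The cohomology of $\Psi_B(k_{\mu})$ is bounded above for every
$\mu\in\Lambda$.
\item[(iii)] $\Psi_B(k_{\nu^-})$ is $k[\Lambda]$ in degree zero, with $A$
acting through $h_{\nu}$.
\end{itemize}
\end{lemma}

\begin{proof}
By (S1)--(S3) and Lemma~\ref{lem:covariants} we have
$\Psi_G(T_{\kappa})=\Phi(e_{\kappa}A)$. The $\theta_w$ are morphisms in
$\cyy$, so Proposition~\ref{prop:borel} gives
$\Psi_B(T_{\kappa})\cong\Phi(e_{\kappa}A)^{\oplus|W|}$. This proves (i).

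The bar resolution shows that $\Ext^i_B(k_{\gamma},k_{\gamma'})=0$ unless
$\gamma\leq\gamma'$ and $i$ is at most the height of $\gamma'-\gamma$. All
weights of $k_{\mu}\bx\obq$ are $\leq\mu$, and its weight space of weight
$\mu$ is $k[\Lambda]$. This gives (ii).

The weights of $T_{\kappa}$ are $\geq w_0\kappa$. So
$\Ext_B(T_{\kappa},k_{\nu^-}\bx\obq)$ vanishes unless $\kappa\geq\nu$. For
$\kappa=\nu$ it is concentrated in degree zero, where it consists of the maps
from the lowest weight line to $k[\Lambda]$. Precomposition with $f$
multiplies such a map by $h_{\nu}(f)$, which proves (iii).
\end{proof}

The next lemma allows us to move an extremal weight around its orbit.

\begin{lemma}\label{lem:reflect}
Let $\alpha$ be a simple root with reflection $s$, and suppose
$n=\langle\mu,\alpha^{\vee}\rangle\geq1$. If $\Psi_B(k_{\mu-j\alpha})=0$ for
$0<j<n$, then $\Psi_B(k_{\mu})\cong\Psi_B(k_{s\mu})$.
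\end{lemma}

\begin{proof}
Let $P$ be the minimal parabolic subgroup attached to $\alpha$, and let
$\omega$ be the corresponding $\omega_i$. We first record three facts.

(a) {\it If $Y$ is a finite dimensional $P_q$-module and
$\langle\gamma,\alpha^{\vee}\rangle=1$, then $\Psi_P(Y\otimes k_{\gamma})=0$.}
Indeed, $(Y\otimes k_{\gamma})\bx\opq$ has an exhaustive increasing
filtration with factors $Z^*\otimes Y\otimes k_{\gamma}\otimes Z'$, where $Z$
and $Z'$ are $P_q$-modules. Since $T_{\pi}$ is a $P_q$-module, (S3) shows
that $\Ext_B(T_{\pi},-)$ vanishes on these factors.

(b) {\it For every $\gamma$ there is an exact triangle}
\[\Psi_P(k_{\gamma+\alpha})\to\Psi_P(k_{\gamma})\to\Psi_B(k_{\gamma}).\]
This comes from the exact sequence \eqref{eq:koszul} in Appendix B.

(c) {\it If $\langle\gamma,\alpha^{\vee}\rangle=0$, then $\Psi_P(k_{\gamma})$
is a direct summand of $\Psi_B(k_{\gamma})$.} Consider the morphism of exact
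sequences in Lemma~\ref{lem:koszul}. Its module $N$ has $\Psi_P(N)=0$ by (a).
So the connecting map $\Psi_P(k_{\gamma})\to\Psi_P(k_{\gamma+\alpha})[1]$ of
the first sequence is an isomorphism. It factors through the connecting map
of the second sequence, hence through $\Psi_B(k_{\gamma})$.

By (b) and the hypothesis, the complexes $\Psi_P(k_{\mu-j\alpha})$ with
$0\leq j<n$ are all isomorphic. One of these weights takes the value $1$ or
$0$ on $\alpha^{\vee}$, and in the second case it has $j>0$. So all these
complexes vanish, by (a) or by (c). Now (b) gives
\[\Psi_B(k_{\mu})\cong\Psi_P(k_{\mu+\alpha})[1],\qquad
\Psi_B(k_{s\mu})\cong\Psi_P(k_{s\mu}).\]
Let $Y$ be the Weyl module of highest weight $\mu+\alpha-\omega$ for the Levi
subgroup of $P$. The weights of $Y\otimes k_{\omega}$ are
$\mu+\alpha,\mu,\ldots,s\mu$, each occurring once. The functor $\Psi_P$ kills
this module by (a), and it kills all the composition factors except the
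submodule $k_{\mu+\alpha}$ and the quotient $k_{s\mu}$. Therefore
$\Psi_P(k_{s\mu})\cong\Psi_P(k_{\mu+\alpha})[1]$.
\end{proof}

\begin{theorem}\label{thm:leading}
The map $h_{\nu}$ induces an algebra isomorphism
\[A/AeA\cong k[\Lambda]^{W_{\nu^-}}.\]
Moreover, multiplication gives $Ae\otimes^{\mathrm{L}}_{eAe}eA\cong AeA$.
\end{theorem}

\begin{proof}
Let $\kappa\in\pi$, and suppose that $\Psi_B(k_{\gamma})=0$ whenever
$\gamma^+<\kappa$. If $\mu\in W\kappa$, then a weight $\gamma$ lying strictly
between $\mu$ and $s_i\mu$ on their root string has $\gamma^+<\kappa$. By
Lemma~\ref{lem:reflect}, the complexes $\Psi_B(k_{\mu})$, $\mu\in W\kappa$,
are therefore all isomorphic to one complex $L_{\kappa}$. Filtering
$T_{\kappa}$ by weights, we find that $\Psi_B(T_{\kappa})$ is an iterated
extension of $|W\kappa|$ copies of $L_{\kappa}$.

If $L_{\kappa}\neq0$, then it has a top non-zero cohomology group, by
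Lemma~\ref{lem:psi}(ii). The top cohomology of an iterated extension of
copies of $L_{\kappa}$ maps onto that group, so $\Psi_B(T_{\kappa})\neq0$. In
view of Lemma~\ref{lem:psi}(i), induction on $\kappa$ shows that
$L_{\kappa}=0$ for all $\kappa\in\pi\setminus\nu$.

Now take $\kappa=\nu$. By Lemma~\ref{lem:psi}, the complex
$\Phi(A)^{\oplus|W|}$ is an iterated extension of $|W\nu|$ copies of
$k[\Lambda]$, placed in degree zero. Thus $\Phi(A)$ is concentrated in degree
zero, which is the second assertion. Also $(A/AeA)^{\oplus|W|}$ has a
filtration by $|W\nu|$ copies of the module $k[\Lambda]$.

Let $K=k[\Lambda]^W$, with its basis of tilting characters. Sending the
character of $Z$ to $[c_{Z,T_{\nu}}]$ defines an algebra homomorphism
$K\to A/AeA$. Its composition with $h_{\nu}$ is the inclusion
$K\subset k[\Lambda]$, followed by the automorphism
$e^{\mu}\mapsto q^{(\mu,\nu^-)}e^{\mu}$. This automorphism commutes with
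$W_{\nu^-}$. So, as $K$-modules, $k[\Lambda]$ is free of rank $|W|$, and
$k[\Lambda]^{W_{\nu^-}}$ has rank $|W\nu|$. The filtration above shows that
$A/AeA$ is a projective $K$-module of rank $|W\nu|$. By
Proposition~\ref{prop:onto} it maps onto a module of the same rank. The
kernel is a torsion submodule, so it is zero.
\end{proof}


\section{Coinvariants of commuting pairs}\label{sec:pairs}

\begin{theorem}\label{thm:main}
Let $G$ be a split connected reductive group with simply connected derived
subgroup, let $k$ be any field, and let $q\in k^{\times}$ be arbitrary. Then
\[\ch:\sk\longrightarrow\qt^W\]
is an isomorphism of algebras.
\end{theorem}

\begin{proof}
Every element of $\sk$ can be written as $x=\sum_{\kappa\in\pi}f_{\kappa}$,
with $f_{\kappa}\in\End_{\ccc}(T_{\kappa})$ and $\pi$ saturated. Let $\nu$ be
maximal in $\pi$. The part of $\ch(x)$ with second index $\nu^-$ is
$h_{\nu}(f_{\nu})$. If $\ch(x)=0$, then by Theorem~\ref{thm:leading} the
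element $f_{\nu}$ is a sum of compositions through modules $T_{\kappa}$ with
$\kappa\in\pi\setminus\nu$. Reversing these compositions does not change
their classes, and expresses $x$ using the smaller set $\pi\setminus\nu$. By
induction, $x=0$.

Let $y\in\qt^W$ have all its second indices in $W\pi$. The part of $y$ with
second index $\nu^-$ lies in $k[\Lambda]^{W_{\nu^-}}$, so it equals
$h_{\nu}(f)$ for some $f$, by Proposition~\ref{prop:onto}. The invariant
$y-\ch(f)$ has its second indices in $W(\pi\setminus\nu)$, and surjectivity
follows by induction. Multiplicativity is Proposition~\ref{prop:ch}.
\end{proof}

In particular, $\sk$ is always a domain. It has a basis of orbit sums,
indexed by $(\Lambda\times\Lambda)/W$ independently of $k$ and $q$, and its
multiplication table is read off from that of $\qt$. The orbit sums with
second index zero span the ring of cocommutative elements of \cite{dl}.

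\bigskip
\noindent{\bf Example.}
Let $G=SL(2)$, with fundamental weight $\omega$ and $(\omega,\omega)=1/2$.
The elements $x_{a,b}=t^{a\omega,b\omega}+t^{-a\omega,-b\omega}$ satisfy
\[x_{a,b}\,x_{c,d}=q^{(bc-ad)/2}x_{a+c,b+d}+q^{(ad-bc)/2}x_{a-c,b-d}.\]
Up to normalization, this is the product-to-sum formula of \cite{fg}.

\bigskip
Next we take $q=1$. Let $C\subset G\times G$ be the closed subscheme defined
by the equation $gg'=g'g$.

\begin{corollary}\label{cor:classical}
Over any field, restriction maps $k[G\times G]^G$ onto $k[T\times T]^W$. An
invariant vanishes on $T\times T$ if and only if it belongs to the ideal of
the scheme $C$.
\end{corollary}

\begin{proof}
To $f\in\End_{\ccc}(X)=\Hom_G(X,X\otimes k[G])$ attach the invariant
\[(g,g')\mapsto\Tr(g'\hat f(g)).\]
These functions span $k[G\times G]^G$. Indeed, filtering the second copy of
$k[G]$ by (S2) gives the factors
$\Hom_G(V_{\lambda},\nabla_{\lambda}\otimes k[G])$, whose elements lift to
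$\End_{\ccc}(T_{\lambda})$ by (S1). On $C$ every covariant $\hat f(g)$
intertwines the actions of $g'$, so commutators in $\ccc$ give functions
vanishing on $C$. We obtain a surjection from ${\mathrm{Sk}}(G_1)$ onto the
image of $k[G\times G]^G$ in $k[C]$. Its composition with restriction to
$T\times T$ is the isomorphism $\ch$. So both maps are isomorphisms.
\end{proof}

Thus the scheme-theoretic image of $C$ in the quotient of $G\times G$ by
conjugation is the normal variety $(T\times T)/W$. In characteristic zero the
image of $k[G\times G]^G$ is all of $k[C]^G$, and we recover the result of
\cite{lny} for these groups. In positive characteristic we make no claim
about invariants of $C$ that do not lift to $G\times G$.

Finally, Theorem~\ref{thm:leading} controls all of the Hochschild homology of
$\ccc$, which is the derived version of the skein algebra.

\begin{theorem}\label{thm:higher}
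For each $n\geq0$, restriction to the torus embeds $\HH_n(\ccc)$ in
$\bigoplus_{\gamma\in\Lambda}\Omega^n(k[\Lambda])$. The space $\HH_n(\ccc)$
has an exhaustive increasing filtration whose factors are the modules of
differential forms $\Omega^n(k[\Lambda]^{W_{\nu}})$, one for each
$\nu\in\Lambda^+$.
\end{theorem}

\begin{proof}
Enumerate $\Lambda^+$ so that every initial segment $\pi$ is saturated. Then
$\HH_n(\ccc)$ is the direct limit of the $\HH_n(A)$. Let $\nu$ be the last
element of $\pi$. The second assertion of Theorem~\ref{thm:leading} and
Keller's localization theorem \cite{kel} give a long exact sequence
\[\cdots\to\HH_n(eAe)\to\HH_n(A)\to\HH_n(A/AeA)\to\cdots.\]
The ring $A/AeA\cong k[\Lambda]^{W_{\nu^-}}$ is the representation ring of a
Levi subgroup with simply connected derived subgroup. It is a polynomial ring
over a Laurent polynomial ring, so its $\HH_n$ is $\Omega^n$. This embeds in
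$\Omega^n(k[\Lambda])$, because the extension of fraction fields is Galois.

The weight components of the functor $r$ induce a map
$r_*:\HH_n(A)\to\bigoplus_{\gamma}\Omega^n(k[\Lambda])$. By induction $r_*$
is injective on $\HH_n(eAe)$ for all $n$, so the long exact sequence breaks
into short exact sequences. The component of $r_*$ at $\gamma=\nu^-$ is
induced by $h_{\nu}$, so its kernel is $\HH_n(eAe)$. Hence $r_*$ is injective
on $\HH_n(A)$.
\end{proof}


\section{Appendix A}\label{sec:appendix-a}

This appendix contains the arguments with canonical bases. Let
$\cbb(\lambda)$ be the crystal of $V_{\lambda}$, with operators
$\tilde e_i,\tilde f_i$. Let $b_{\mu}$ be its element of extremal weight
$\mu$, and let $\cbb_w(\lambda)$ be the Demazure crystal. With our
comultiplication, $\tilde f_i$ acts on the first factor of $b\otimes b'$
exactly when $\varphi_i(b)>\varepsilon_i(b')$. For a subset $\Sigma$ of a
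crystal, let ${\cal F}_i\Sigma$ be its closure under $\tilde f_i$. Write $*$
for the Demazure product on $W$. We use the following published results. The
statements about modules hold over $\mz[q^{\pm1}]$, and therefore over $k$.

\begin{itemize}
\item[(A1)] (\cite[Chapter 27]{lus}) The module
$M=V_{\lambda}\otimes V_{\kappa}$ has a canonical basis indexed by
$\cbb(\lambda)\otimes\cbb(\kappa)$. Let $\Xi\subset\Lambda^+$ be closed
upwards. The basis elements in the components with highest weight in $\Xi$
span a submodule $M_{\Xi}$. If $\gamma$ is minimal in $\Xi$, then
$M_{\Xi}/M_{\Xi\setminus\gamma}$ is a direct sum of copies of $V_{\gamma}$
with their canonical bases, one for each component of highest weight
$\gamma$.

The bar involution of $M$ applies only $E$'s to the first factor.
Consequently, if a $B_q$-submodule $D\subset V_{\lambda}$ is spanned by
canonical basis elements, so is $D\otimes V_{\kappa}$, with the evident index
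set. In particular, $v_{\lambda}\otimes v_{\mu}$ is the basis element indexed
by $b_{\lambda}\otimes b_{\mu}$.

\item[(A2)] (\cite{k93}) The module $D_{w\lambda}$ is spanned by the
canonical basis elements indexed by $\cbb_w(\lambda)$. We have
${\cal F}_i\cbb_w(\lambda)=\cbb_{s_i*w}(\lambda)$. If an $i$-string meets
$\cbb_w(\lambda)$, then it is contained in it or meets it in its top element.

\item[(A3)] (\cite{llm}, \cite{j03}) Every component of
$\cbb(\lambda)\otimes\cbb(\kappa)$ meets $b_{\lambda}\otimes\cbb(\kappa)$ in
a Demazure crystal.

\item[(A4)] (\cite{k91}) The sum of the subspaces $F_i^{(n)}V_{\kappa}$ with
$n>m$ is spanned by the canonical basis elements with $\varepsilon_i>m$.

\item[(A5)] (\cite{lit}, \cite{k96}) Littelmann's paths realize the crystals
$\cbb(\lambda)$. Extremal elements correspond to straight paths, and tensor
products correspond to concatenation.
\end{itemize}

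The first lemma is Littelmann's proof of the
Parthasarathy--Ranga Rao--Varadarajan conjecture, in its refined form.

\begin{lemma}\label{lem:fold}
Let $\nu$ and $\lambda$ be dominant, and let $\mu\in W\lambda$. The component
of $b_{\nu}\otimes b_{\mu}$ in $\cbb(\nu)\otimes\cbb(\lambda)$ has highest
weight $(\nu+\mu)^+$. If $b_{\nu}\otimes b_{\mu'}$ lies in the same component
for some $\mu'\in W\lambda$, then $\mu'\in W_{\nu}\mu$.
\end{lemma}

\begin{proof}
Consider a path which stays in the dominant chamber up to some time and is
straight afterwards. The path of $b_{\nu}\otimes b_{\mu}$ has this form. If
the path leaves the chamber, choose the wall $i$ through which it first does
so. The highest applicable power of $\tilde e_i$ reflects the part after that
moment, giving a path of the same form with a higher endpoint. After finitely
many steps we reach the highest path of the component. It is obtained by
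applying $x\mapsto x^+$ to every point of the original path. This proves the
first statement.

If $\mu'$ gives the same highest path, then $(\nu+t\mu)^+=(\nu+t\mu')^+$ for
$0\leq t\leq1$. So $\nu+t\mu'=w(\nu+t\mu)$ for one $w\in W$ and infinitely
many $t$. Hence $w\nu=\nu$ and $w\mu=\mu'$.
\end{proof}

The first part of the next lemma is a quantum form of a theorem of Polo and
Mathieu; compare \cite{vdk} and \cite{j06}.

\begin{lemma}\label{lem:flag}
Let $\lambda,\kappa$ be dominant, and let $w$ be longest in $wW_{\lambda}$.
Intersecting $D_{w\lambda}\otimes V_{\kappa}$ with the submodules $M_{\Xi}$
gives a filtration by direct sums of Demazure modules. The multiplicity of
$D_{w\lambda}$ in it is the number of $b\in\cbb(\kappa)$ of weight zero with
$\varepsilon_i(b)\leq\langle\lambda-\eta_w,\alpha_i^{\vee}\rangle$ for all
$i$.
\end{lemma}

\begin{proof}
If $\Sigma$ is a Demazure crystal, the string property in (A2) and the tensor
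product rule give
${\cal F}_i(\Sigma\otimes\cbb(\kappa))=({\cal F}_i\Sigma)\otimes\cbb(\kappa)$.
So if a component of highest weight $\gamma$ meets
$b_{\lambda}\otimes\cbb(\kappa)$ in $\cbb_x(\gamma)$, then it meets
$\cbb_w(\lambda)\otimes\cbb(\kappa)$ in $\cbb_{w*x}(\gamma)$. The first
statement now follows from (A1)--(A3).

Put $\lambda_i=\langle\lambda,\alpha_i^{\vee}\rangle$. The components with
$\gamma=\lambda$ have highest elements $b_{\lambda}\otimes b$, where $b$ has
weight zero and $\varepsilon_i(b)\leq\lambda_i$ for all $i$. Such a component
contributes $D_{w\lambda}$ if and only if $w*x\in wW_{\lambda}$. As $w$ is
longest in its coset, this means $w*x=w$. Equivalently, $s_i\not\leq x$ for
every $i$ with $ws_i>w$.

For these $i$ we have $\lambda_i>0$. So $s_i\leq x$ if and only if
$\cbb_x(\lambda)$ contains the image of the highest element under
$\tilde f_i$, that is, if and only if $\tilde f_i(b_{\lambda}\otimes b)$ lies
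in $b_{\lambda}\otimes\cbb(\kappa)$. By the tensor product rule this happens
exactly when $\varepsilon_i(b)=\lambda_i$. The condition on $b$ is therefore
$\varepsilon_i(b)\leq\lambda_i-1$ for all $i$ with $ws_i>w$, as claimed.
\end{proof}


\section{Appendix B}\label{sec:appendix-b}

Here we give the two computations in rank one that were used above.

\begin{lemma}\label{lem:sl2}
Let $Z$ and $X$ be tilting modules for the quantum $SL(2)$, and let
$f:Z\otimes X\to X\otimes Z$ be a homomorphism. Then
\[\Tr(\tau f\mid Z_m\otimes X_n)=\Tr(\tau f\mid Z_{-m}\otimes X_{-n})\]
for all $m,n\in\mz$.
\end{lemma}

\begin{proof}
Indecomposable tilting modules are summands of tensor powers of the
two-dimensional module, and the homomorphisms between these powers are
spanned by Temperley--Lieb diagrams \cite{dps}. So we may assume that $f$ is
such a diagram. Extend $k$ by an element $\zeta$ with $\zeta^2=-q$. In a
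weight basis $y_+,y_-$ we can take the cup to be
$\zeta y_+\otimes y_-+\zeta^{-1}y_-\otimes y_+$, and the cap to be the
functional with the same coefficients.

Read $y_+$ and $y_-$ as the upward and downward orientations of a strand.
Taking the trace of $\tau f$ closes the diagram, without further turning, to
a family of disjoint simple closed curves on a flat torus. The trace is a sum
over the orientations of this family. An orientation contributes $\zeta$ to
the power of its signed number of half-turns, and its homology class
determines $(m,n)$. A contractible component is null-homologous, and a
non-contractible component has total turning zero. Reversing all the
non-contractible components therefore preserves the contribution and changes
$(m,n)$ to $(-m,-n)$.
\end{proof}

Let $P$ be the minimal parabolic subgroup attached to the simple root
$\alpha$, with Levi subgroup $L$, and let $\omega$ be the corresponding
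$\omega_i$. Let $Y$ be the two-dimensional $P_q$-module with basis $y_+,y_-$
of weights $\omega,\omega-\alpha$. Write its coaction as
\[y_+\mapsto y_+\otimes a+y_-\otimes c,\qquad
y_-\mapsto y_+\otimes b+y_-\otimes d.\]
In $\obq$ we have $\bar c=0$, $\bar a=e^{\omega}$ and
$\bar d=e^{\omega-\alpha}$.

\begin{lemma}\label{lem:koszul}
For every $\gamma\in\Lambda$, left multiplication by $c$ gives an exact
sequence in $\cyy$,
\begin{equation}\label{eq:koszul}
0\to k_{\gamma+\alpha}\bx\opq\to k_{\gamma}\bx\opq\to k_{\gamma}\bx\obq\to0.
\end{equation}
For $N=Y^*\otimes k_{\gamma+\omega}$, there is a morphism from the exact
sequence
\[0\to k_{\gamma+\alpha}\bx\opq\to N\bx\opq\to k_{\gamma}\bx\opq\to0\]
to \eqref{eq:koszul} which is the identity on the left hand terms.
\end{lemma}

\begin{proof}
The Hopf algebra $\coo(L_q)$ has the usual monomial basis
$e^{\delta}a^ib^jc^l$ $(i\geq0)$ and $e^{\delta}d^ib^jc^l$ $(i>0)$, where
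$\langle\delta,\alpha^{\vee}\rangle=0$. The element $c$ commutes with the
generators up to non-zero scalars. The monomials with $l=0$ restrict to a
basis of $\coo((B\cap L)_q)$. So left multiplication by $c$ on $\coo(L_q)$ is
injective, with cokernel $\coo((B\cap L)_q)$.

Inflation and restriction make $\coo(L_q)$ a split Hopf subalgebra of $\opq$.
By the fundamental theorem on Hopf modules, multiplication gives
$\opq\cong\coo(L_q)\otimes J$, where $J$ is the space of elements invariant
under left translation by $L_q$. Similarly
$\obq\cong\coo((B\cap L)_q)\otimes J'$. The restriction map $J\to J'$ is
surjective because $\opq\to\obq$ is. It is injective because the enveloping
algebra of $P_q$ is the product of those of $L_q$ and $B_q$. Hence
\eqref{eq:koszul} is an exact sequence of $\ogq$-modules.

In $k_{\gamma}\bx\opq$, formula \eqref{eq:coaction} gives
\[c\mapsto c\otimes e^{\gamma+\alpha},\qquad
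a\mapsto a\otimes e^{\gamma}+c\otimes S^{-1}(\bar b)\,e^{\gamma+\omega}.\]
The first formula shows that multiplication by $c$ is a morphism in $\cyy$.
Together they show that $a$ and $c$ span a $B_q$-submodule isomorphic to $N$,
with submodule $k_{\gamma+\alpha}$ and quotient $k_{\gamma}$. Its inclusion
extends $\opq$-linearly to a morphism $N\bx\opq\to k_{\gamma}\bx\opq$, which
restricts to multiplication by $c$ on $k_{\gamma+\alpha}\bx\opq$. This is the
required morphism of exact sequences.
\end{proof}


\end{document}
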